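\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbR}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}

\title{Leading Order Asymptotics for the Hard Wall Probability of Random Matrix Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the probability that every eigenvalue of an $N\times N$ random matrix lies above its classical location, or above the corresponding eigenvalue of an independent matrix. For regular one-cut $\beta$-ensembles both probabilities are $\exp(-(\frac{4}{9\pi^2}+o(1))(\log N)^3)$, whatever $\beta$ and the potential, in contrast with the $(\log N)^2$ rate of Bolthausen, Deuschel and Giacomin~\cite{BDG} for the planar free field. We also identify the profile to which the spectrum is repelled. The proof rests on a Gaussian comparison for the smoothed counting function which remains accurate for events of stretched exponential probability.
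\end{abstract}

\section{Introduction}
\subsection{Setup and Results}

Fix $\beta>0$ and a potential $V:\bbR\to\bbR$. Let $\lambda_1<\dots<\lambda_N$ be the $\beta$-ensemble, with law
\begin{equation}\label{e:law}
\bbP(d\lambda)\propto\prod_{k<l}|\lambda_k-\lambda_l|^\beta\,e^{-\frac{\beta N}{2}\sum_kV(\lambda_k)}\,d\lambda .
\end{equation}
We make the usual regular one-cut assumptions, as in~\cite{BEY,BMP}.
\begin{itemize}
\item $V$ is real analytic and $\inf V''>-\infty$. For some $M_0,c,C>0$ and all $x\ge M_0$, we have $V'(x)\ge c$ and $\sup_{y\in[M_0,x]}V'(y)/y\le CV(x)$. The same holds for $V(-x)$.
\item The equilibrium measure is supported on one interval, which we normalize to be $[0,1]$. Its density is $\rho(x)=r(x)\sqrt{x(1-x)}$, with $r$ analytic and positive on $[0,1]$. The function $V(x)/2-\int\log|x-t|\rho(t)dt$ is minimal only on $[0,1]$.
\end{itemize}
A quadratic $V$ with $\beta=1,2,4$ gives the eigenvalues of the GOE, GUE and GSE.

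Let $F$ be the distribution function of $\rho$, and define $\gamma(s)\in[0,1]$ by $NF(\gamma(s))=s$. The \emph{classical locations} are $\gamma_k:=\gamma(k)$. We write
\[
L:=\log N,\qquad \hat k:=\min(k,N+1-k),\qquad H(x):=NF(x)-\#\{k:\lambda_k\le x\}.
\]
The height function $H$ is a log-correlated field, and its hard wall event is
\[
\{H\ge0\}=\{\lambda_k\ge\gamma_k\text{ for all }k\}.
\]

We also allow a random wall. Let $\lambda'$ be an independent ensemble with the same $N$ and $V$, parameter $\beta'\in(0,\infty]$ and height function $H'$. Here $\beta'=\infty$ means that $\lambda'_k=\gamma_k$. For $a\in(0,1]$ set
\[
\Omega_N(a):=\{\lambda_k\ge\lambda_k'\text{ for all $k$ with }\hat k\le N^a\}.
\]

\begin{theorem}\label{t:main}
For all $\beta\in(0,\infty)$, $\beta'\in(0,\infty]$ and $a\in(0,1]$, as $N\to\infty$,
\[
-\log\bbP(\Omega_N(a))=\Big(\frac{4a^3}{9\pi^2}+o(1)\Big)(\log N)^3 .
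\]
\end{theorem}

Taking $a=1$ constrains the whole spectrum.

\begin{corollary}\label{c:main}
If $\lambda'$ is an independent copy of $\lambda$, then both $\bbP(\lambda_k\ge\gamma_k\ \forall k)$ and $\bbP(\lambda_k\ge\lambda_k'\ \forall k)$ are equal to
\[
\exp\Big(-\Big(\frac{4}{9\pi^2}+o(1)\Big)(\log N)^3\Big).
\]
\end{corollary}

For independent GUE matrices $M,M'$, the second event says that $M-UM'U^*$ is positive semidefinite for some unitary $U$.

To describe the conditioned spectrum, let $D:=H-H'$ and
\[
\kappa_\beta:=\frac1\pi\sqrt{2/\beta},\qquad \kappa:=\sqrt{\kappa_\beta^2+\kappa_{\beta'}^2}.
\]
For integers $j\ge1$ put $\varphi_j:=L-3j$ and
\[
A_j^-:=\frac1\kappa\int_j^{j+1}D\big(\gamma(Ne^{-3t})\big)dt,\qquad
A_j^+:=\frac1\kappa\int_j^{j+1}D\big(\gamma(N-Ne^{-3t})\big)dt .
\]
These are averages over the windows of indices with $\varphi_j-3\le\log\hat k\le\varphi_j$.

\begin{theorem}\label{t:rep}
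Let $0<b_1<b_2<a\le1$. Under $\bbP(\cdot\,|\,\Omega_N(a))$,
\[
\frac1{L^2}\sum_{j:\ b_1L\le\varphi_j\le b_2L}|A_j^\pm-\varphi_j|\longrightarrow0\quad\text{in probability.}
\]
\end{theorem}

Thus, on average near the index $k$, the spectrum is repelled from the wall by $\kappa\log\hat k$ level spacings.

\subsection{Top-level proof}

Fix a small $\eps\in(0,a/10)$, let $\cJ:=\{j:3\eps L\le\varphi_j\le(a-3\eps)L\}$, and set
\begin{equation}\label{e:Z}
Z:=\sum_{j\in\cJ}\varphi_j(A_j^-+A_j^+),\qquad
S:=2\sum_{j\in\cJ}\varphi_j^2=\Big(\frac{2a^3}9+O(\eps)\Big)L^3 .
\end{equation}
In this subsection the implicit constants do not depend on $\eps$. The single statistic $Z$ will carry the whole cost of the wall. It has a Gaussian upper tail, and it is far more expensive to satisfy the constraint without raising it.

\begin{proposition}\label{p:upper}
For $v$ of order $L^3$,
\begin{equation}\label{e:Ztail}
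\bbP(Z\ge v)\le\exp\Big(-\Big(\frac2{\pi^2}-o(1)\Big)\frac{v^2}S\Big).
\end{equation}
Moreover, for large $N$,
\begin{equation}\label{e:Rtail}
\bbP\Big(\Omega_N(a),\ \min_{j\in\cJ,\,\pm}(A_j^\pm-\varphi_j)<-3\eps L\Big)\le e^{-L^4}.
\end{equation}
\end{proposition}

For the opposite bound we move the particles by an explicit map. We write $\Ent$ for relative entropy.

\begin{proposition}\label{p:lower}
There are laws $\bbQ=\bbQ_N$ for $(\lambda,\lambda')$ such that $\bbQ(\Omega_N(a))\to1$ and, for large $N$,
\[
\Ent(\bbQ|\bbP)\le\Big(\frac{4a^3}{9\pi^2}+O(\eps)\Big)L^3 .
\]
\end{proposition}

Both theorems follow quickly from these two propositions.

\begin{proof}[Proof of Theorem~\ref{t:main}]
On $\Omega_N(a)$, outside the event in~\eqref{e:Rtail}, we have $Z\ge S-O(\eps)L^3$. Hence~\eqref{e:Ztail} gives
\[
\bbP(\Omega_N(a))\le e^{-L^4}+\exp\big(-2\pi^{-2}S+O(\eps)L^3\big).
\]
In the other direction, apply the entropy inequality
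\[
\log\bbP(\Omega)\ge-\frac{\Ent(\bbQ|\bbP)+\log2}{\bbQ(\Omega)}
\]
to the law in Proposition~\ref{p:lower}. Now let $N\to\infty$ and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rep}]
By~\eqref{e:Ztail} and Theorem~\ref{t:main}, if $\eps$ is small then
\[
\bbP(Z\ge S+\sqrt\eps L^3)=o\big(\bbP(\Omega_N(a))\big).
\]
Together with~\eqref{e:Rtail}, this shows that with conditional probability tending to one,
\[
\sum_{j\in\cJ,\,\pm}\varphi_j\big(A_j^\pm-\varphi_j+3\eps L\big)=O(\sqrt\eps)L^3
\]
and every summand is non-negative. The sum in the theorem is then $O(\sqrt\eps/b_1)L^2$, and $\eps$ is arbitrary.
\end{proof}

\subsection{Discussion}

A random surface conditioned to avoid a wall moves away from it until its downward spikes fit. For the Gaussian free field in a planar box of side $N$, with the wall placed in the bulk, Bolthausen, Deuschel and Giacomin~\cite{BDG} showed that the cost is a multiple of a capacity times $(\log N)^2$. Fels, Louidor and Wu~\cite{FLW} found the order of the next term.

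Eigenvalue counting functions form another basic family of log-correlated fields. Their Gaussian fluctuations were established in~\cite{Joh,Gus,BMP}. The leading order of their maximum was found in~\cite{CFLW} for $\beta=2$, and in~\cite{BLZ} for all $\beta$ in the bulk. These results describe typical spectra. To our knowledge the hard wall problem for these fields was open, and not even the order of $\log\bbP(\Omega_N(1))$ was known for the GUE.

The third power of the logarithm comes from the spectral edges. Near the index $k$ the spikes of $H$ have depth about $\kappa_\beta\log\hat k$. Each multiplicative window of indices has a capacity of order one and must be lifted separately. There are of order $\log N$ windows, and each costs of order $(\log N)^2$. The required lift and the fluctuations are both proportional to $\beta^{-1/2}$, so $\beta$ drops out.

The upper bound uses the splitting of~\cite{FLW} into a one-dimensional capacitor component, here $Z$, and a remainder whose minima have a much thinner tail. Our field is not Gaussian, so the two parts are not independent. We estimate them separately through Lemma~\ref{l:comp}, which is the main tool of the paper. Its proof uses the generator of Dyson Brownian motion, as in the Stein method of~\cite{LLW}, and the change of variables of~\cite{Shc}. To reach very small probabilities, we bound the errors by a multiple of the test function itself. A related use of Gronwall's inequality appears in~\cite{EX}. The lower bound is the entropy method of~\cite{BDZ}, with a transport map in place of a Gaussian shift.

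We obtain only the leading order. We expect the same constant for Wigner matrices with non-degenerate diagonal entries, but our proof relies on~\eqref{e:law} and does not cover them.

\subsection*{Organization of the paper}
Section~\ref{s:pre} fixes notation and states the auxiliary lemmas. Propositions~\ref{p:upper} and~\ref{p:lower} are proved in Sections~\ref{s:upper} and~\ref{s:lower}. Section~\ref{s:aux} contains the proofs of the auxiliary lemmas.

\section{Preliminaries}\label{s:pre}
\subsection{Notation}

From now on $N$ is large. Constants, including those in $\lesssim$ and $\asymp$, may depend on $\beta,\beta',V,a$ and $\eps$ unless we say otherwise.

Let $\rho_{\rm sc}$ be the semicircle density on $[-2,2]$, with distribution function $F_{\rm sc}$. Let $g:=F^{-1}\circ F_{\rm sc}$, extended to $\bbR$ as in Lemma~\ref{l:change} below. For $w$ in the upper half of the unit disc put
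\[
z=z(w):=-(w+1/w),\qquad P_w(x):=\im\frac1{x-z}.
\]
Then $\int(x-z)^{-1}\rho_{\rm sc}(x)dx=w$, and $P_w/\pi$ is a Cauchy density. We define the smoothed field and its Gaussian counterpart by
\begin{align*}
X_\beta(w)&:=\sqrt{\beta/2}\,\Big(\int H(g(x))P_w(x)dx+\big(\tfrac12-\tfrac1\beta\big)\arg(1-w^2)\Big),\\
Y(w)&:=\sum_{n\ge1}\xi_n\frac{\im w^n}{\sqrt n},
\end{align*}
where the $\xi_n$ are independent standard Gaussians.

We call $w$ \emph{admissible} if $w=e^{-y+i\theta}$ (left edge) or $w=-e^{-y-i\theta}$ (right edge), with
\[
N^{-1/3+\eps}\lesssim\theta\lesssim N^{-\eps},\qquad 0<y\le\theta .
\]
Then $\im z\asymp y\theta$, and $P_w$ averages over a number of particles of order
\[
\ell(w):=Ny\theta^2 .
\]
Finally, $\sigma(v):=1/(1+e^{-v})$. This function satisfies $|\sigma'|,|\sigma''|\le\sigma\le\min(1,e^v)$.

\subsection{Auxiliary lemmas}

We use the following published estimates. Part (a) is~\cite[Theorem 2.4]{BEY}. Parts (b)--(d) are Theorem 1.1 and Corollaries 1.5 and 1.6 of~\cite{BMP}.

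\begin{lemma}\label{l:cited}
\begin{itemize}
\item[(a)] For each $\xi>0$ there is $c>0$ such that, for all $k$,
\[
\bbP\big(|\lambda_k-\gamma_k|>N^{-2/3+\xi}\hat k^{-1/3}\big)\le e^{-N^c}.
\]
\item[(b)] Let $s_N$ and $m_V$ be the Stieltjes transforms of the empirical measure and of $\rho$. There are $\eta_0,C>0$ such that for $n\ge1$ and $\zeta=E+i\eta$, with $0<\eta\le\eta_0$ and $-\eta\le E\le1+\eta$,
\[
\bbE|s_N(\zeta)-m_V(\zeta)|^n\le\frac{(Cn)^{n/2}}{(N\eta)^n}+\frac{(Cn)^n}{N^n|\zeta(\zeta-1)|^{n/2}}.
\]
\item[(c)] For each $A>0$ there is $C$ such that, if $a_N/L\to\infty$, then with probability at least $1-N^{-A}$,
\begin{equation}\label{e:logrig}
|\lambda_k-\gamma_k|\le CLN^{-2/3}\hat k^{-1/3}\quad\text{for all }a_N\le k\le N-a_N .
\end{equation}
\item[(d)] For $0\le x\le N^{2/3}$, the probability that some $\lambda_k$ lies at distance more than $xN^{-2/3}$ from $[0,1]$ is at most $Ce^{-cx^{3/4}}$.
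\end{itemize}
\end{lemma}

Let $\cR$ be the event that $\sup|H|\le N^{\eps/4}$ and that all particles lie within $N^{-2/3+\eps/4}$ of $[0,1]$. Let $\cR_1$ be the event~\eqref{e:logrig} with $A=10$ and $a_N=L^{11/10}$. Since $\gamma_k-\gamma_{k-1}\asymp N^{-2/3}\hat k^{-1/3}$,
\begin{equation}\label{e:events}
\bbP(\cR^\complement)\le e^{-N^c},\qquad\bbP(\cR_1^\complement)\le N^{-10},\qquad\sup|H|\le2L^{11/10}\text{ on }\cR_1 .
\end{equation}
The corresponding events for $\lambda'$ are $\cR'$ and $\cR_1'$. The next four lemmas are proved in Section~\ref{s:aux}.

\begin{lemma}\label{l:change}
The map $g$ extends to an increasing homeomorphism of $\bbR$ which is analytic, with $g'>0$, on an open interval $I_0\supset[-2,2]$. On $I_0^N$ the density of the points $x_k:=g^{-1}(\lambda_k)$ is proportional to
\[
\prod_{k<l}|x_k-x_l|^\beta\exp\Big(-\frac{\beta N}4\sum_kx_k^2+U(x)\Big),\qquad\text{where}\quad|\partial_kU|\lesssim1+\sup|H| .
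\]
\end{lemma}

\begin{lemma}[Gaussian comparison]\label{l:comp}
Let $w_1,\dots,w_J$ be admissible, and let $\Psi:\bbR^J\to[0,1]$ be smooth with
\[
\sum_i|\partial_i\Psi|\le\alpha\Psi,\qquad\sum_{i,l}|\partial_i\partial_l\Psi|\le\alpha^2\Psi
\]
for some $\alpha\ge1$. Write $X_\beta$ and $Y$ for the vectors of values at the $w_i$.
\begin{itemize}
\item[(a)] If $\ell(w_i)\gtrsim N^\eps$ for all $i$ and $\alpha\le L^6$, then, uniformly in $J$,
\[
\bbE\Psi(X_\beta)\le2\,\bbE\Psi(Y)+e^{-N^c}.
\]
\item[(b)] If $J=1$, $\ell(w_1)\gtrsim L^{1/4}$ and $\alpha\lesssim1$, then
\[
\bbE\Psi(X_\beta)\le N^{o(1)}\big(\bbE\Psi(Y)+N^{-10}\big).
\]
\end{itemize}
\end{lemma}

\begin{lemma}\label{l:cov}
For admissible $w,w'$ at the same edge,
\[
\cov(Y(w),Y(w'))=\frac12\log\frac{|y+y'-i(\theta+\theta')|}{|y+y'-i(\theta-\theta')|}+O(N^{-2\eps}).
\]
At opposite edges the covariance is $O(N^{-2\eps})$.
\end{lemma}

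\begin{lemma}\label{l:min}
Let $(W_u)_{0\le u<M}$ be centered Gaussian, with $\bbE(W_u-W_v)^2\ge\log|u-v|-C$ for $u\ne v$. Then $\bbE\min_uW_u\le-(1-o(1))\log M$ as $M\to\infty$ with $C$ fixed.
\end{lemma}

\section{Proof of the upper bound (Proposition~\ref{p:upper})}\label{s:upper}

We work with the smoothed difference
\[
X(w):=\frac1{\pi\kappa}\int D(g(x))P_w(x)\,dx .
\]
Up to a bounded deterministic term, $X$ equals $(\kappa_\beta X_\beta-\kappa_{\beta'}X'_{\beta'})/\kappa$. Here $X'_{\beta'}$ is built from $\lambda'$, and is omitted when $\beta'=\infty$.

We sample $X$ on a grid. Let $B:=\lceil L^{10}\rceil$. For $j\in\cJ$ and each edge $\pm$, the \emph{window} $(j,\pm)$ consists of the admissible points with
\[
\theta=(3\pi/2)^{1/3}e^{-t},\quad t\in[j,j+1)\cap(BN)^{-1}\mathbb Z,\qquad y=N^{\eps-1}e^{2j}.
\]
At these points
\begin{equation}\label{e:scales}
\ell(w)\asymp N^\eps,\qquad y/\theta\asymp N^\eps e^{-\varphi_j}\lesssim N^{-2\eps}.
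\end{equation}
Split each window into $B$ \emph{blocks} of $N$ consecutive points. For a field $W$ on the grid, let $\bar A_j^\pm(W)$ be its mean over the window, and put
\[
\bar Z(W):=\sum_{j\in\cJ,\,\pm}\varphi_j\bar A_j^\pm(W),\qquad
R_j^\pm(W):=\frac1B\sum_I\min_IW-\bar A_j^\pm(W),
\]
where $I$ runs over the blocks of the window.

The first lemma links these quantities to the wall, the second estimates them for the Gaussian field, and the third transfers the estimates.

\begin{lemma}\label{l:det}
On $\cR\cap\cR'$ we have $|A_j^\pm-\bar A_j^\pm(X)|\le1$ for all $j\in\cJ$. If $\Omega_N(a)$ also holds, then $X\ge-1$ on the grid.
\end{lemma}

\begin{lemma}\label{l:gauss}
We have $\var\bar Z(Y)\le(\pi^2/4+o(1))S$. Moreover, for $j\in\cJ$,
\[
\bbP\big(R_j^\pm(Y)\ge-\varphi_j+2\eps L+1\big)\le e^{-cL^9}.
\]
\end{lemma}

\begin{lemma}\label{l:transfer}
Let $G$ be $\bar Z/L^2$ or one of the $R_j^\pm$. Then for all $v\in\bbR$,
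\[
\bbP(G(X)\ge v)\le C\,\bbP(G(Y)\ge v-C)+Ce^{-L^5}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:upper}]
On $\cR\cap\cR'$ we have $|Z-\bar Z(X)|\le L^2$. Therefore
\[
\bbP(Z\ge v)\le C\,\bbP\big(\bar Z(Y)\ge v-CL^2\big)+Ce^{-L^5},
\]
and the variance bound in Lemma~\ref{l:gauss} gives~\eqref{e:Ztail}.

On $\Omega_N(a)\cap\cR\cap\cR'$, Lemma~\ref{l:det} gives $R_j^\pm(X)\ge-A_j^\pm-2$. If also $A_j^\pm<\varphi_j-3\eps L$, then $R_j^\pm(X)\ge-\varphi_j+3\eps L-2$. By Lemmas~\ref{l:gauss} and~\ref{l:transfer}, this has probability at most $Ce^{-L^5}$. A union bound over the windows gives~\eqref{e:Rtail}.
\end{proof}

\subsection{Proof of Lemma~\ref{l:det}}

By symmetry we consider the left edge. Both $\kappa A_j^-$ and $\kappa\bar A_j^-(X)$ are integrals of $D\circ g$ against probability measures.

The first measure is the law of $F_{\rm sc}^{-1}(e^{-3t})$, with $t$ uniform on $[j,j+1]$. It has a smooth density on an interval of length $\asymp\theta^2$. The second is a mixture of Cauchy laws with centers $-2\cosh y\cos\theta$ and widths $2\sinh y\sin\theta$. We have
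\[
F_{\rm sc}(-2\cos\theta)=\frac{\theta-\sin\theta\cos\theta}\pi=\frac{2\theta^3}{3\pi}\big(1+O(\theta^2)\big).
\]
So, by~\eqref{e:scales}, the center agrees with $F_{\rm sc}^{-1}(e^{-3t})$ up to $O(N^{-2\eps}\theta^2)$, and so do their derivatives in $t$. The widths are $O(N^{-2\eps}\theta^2)$, and neighboring centers are $O(N^{-\eps})$ widths apart. The two measures are therefore within $O(N^{-\eps})$ in total variation. Since $|D|\le2N^{\eps/4}$, the first claim follows.

If $x\le\gamma(N^a/2)$, then on $\cR$ at most $N^a$ of the $\lambda_k$ lie in $(-\infty,x]$. On $\Omega_N(a)$ this gives $D(x)\ge0$. The set $\{x:g(x)>\gamma(N^a/2)\}$ is at distance $\gtrsim\theta^2$ from $\re z$, so it has $P_w$-mass $O(N^{-2\eps})$. This gives the second claim.\qed

\subsection{Proof of Lemma~\ref{l:gauss}}

By Lemma~\ref{l:cov}, all variances on the grid are at most $L$. For two grid points at the same edge,
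\[
\cov(Y(w),Y(w'))\le K(t-t')+O(N^{-2\eps}),\qquad K(t):=\tfrac12\log\coth\tfrac{|t|}2 .
\]
The kernel $K$ decreases in $|t|$, and
\[
\int_\bbR K=2\sum_{n\text{ odd}}n^{-2}=\frac{\pi^2}4 .
\]

Write $\bar Z(Y)=B^{-1}\sum_I\varphi_I\bar Y_I$. Here $I$ runs over all blocks, $\bar Y_I$ is the mean over $I$, and $\varphi_I$ is the weight of its window. Up to $O(N^{-2\eps})$, the covariance of $\bar Y_I$ and $\bar Y_{I'}$ is at most $K((n-1)/B)$ for blocks $n\ge2$ apart. It is at most $L$ for $n\le1$, and it vanishes at opposite edges. The matrix of these upper bounds has row sums at most
\[
B\pi^2/4+3L+O(BLN^{-2\eps}).
\]
The weights are non-negative and $\sum_I\varphi_I^2=BS$. The inequality $2\varphi_I\varphi_{I'}\le\varphi_I^2+\varphi_{I'}^2$ now gives the variance bound.

Next fix a window. Each block contains $M\asymp\theta/(By)$ points whose successive angles differ by $\asymp y$, and $\log M=\varphi_j-\eps L-O(\log L)$. By Lemma~\ref{l:cov}, the values of $Y$ at these points satisfy the hypothesis of Lemma~\ref{l:min}. Hence
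\begin{equation}\label{e:meanR}
\bbE R_j^\pm(Y)\le-\varphi_j+2\eps L .
\end{equation}

For a selection $\mathbf w=(w_I)$ of one point in each block of the window, let $Y_{\mathbf w}:=B^{-1}\sum_IY(w_I)$. Take two selections $\mathbf w,\mathbf w'$. By Lemma~\ref{l:cov}, the increments $Y(w_I)-Y(w_I')$ for two blocks $n$ apart have covariance $O(1/n)$ if $n\ge2$, and $O(L)$ otherwise. Thus
\[
\var(Y_{\mathbf w}-Y_{\mathbf w'})\lesssim(L+\log B)/B\lesssim L^{-9}.
\]
Now $\bar A_j^\pm(Y)$ is an average of the $Y_{\mathbf w'}$, and $R_j^\pm(Y)=\min_{\mathbf w}(Y_{\mathbf w}-\bar A_j^\pm(Y))$. This is a minimum of centered Gaussians with variances $O(L^{-9})$. The Borell--TIS inequality and~\eqref{e:meanR} finish the proof.\qed

\subsection{Proof of Lemma~\ref{l:transfer}}

Replace each $\min_IW$ in $G$ by $-L^{-1}\log\sum_{w\in I}e^{-LW(w)}$. Since $|I|=N$, the resulting function $\tilde G$ is within $1$ of $G$. It satisfies
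\[
\sum_i|\partial_i\tilde G|\le2,\qquad\sum_{i,l}|\partial_i\partial_l\tilde G|\le2L .
\]
So $\Psi:=\sigma(L^5(\tilde G-v+1))$ meets the hypothesis of Lemma~\ref{l:comp}(a). This remains true if its argument is translated, or multiplied by a constant in $[-1,1]$.

Apply that lemma first to $\lambda$ and then, if $\beta'<\infty$, to $\lambda'$. For independent copies $Y_1,Y_2$ of $Y$, the field $(\kappa_\beta Y_1-\kappa_{\beta'}Y_2)/\kappa$ has the law of $Y$. We obtain
\[
\bbE\Psi(X)\le4\,\bbE\Psi(Y+h)+3e^{-N^c},
\]
with $h$ deterministic and bounded. Finally, $\Psi(X)\ge\frac12$ when $G(X)\ge v$, while $\Psi(Y+h)\le e^{-L^5}$ when $G(Y)<v-C$.\qed

\section{Proof of the lower bound (Proposition~\ref{p:lower})}\label{s:lower}

We push the two spectra apart by slightly more than their largest typical fluctuation. Let $u(x):=\sqrt{x(1-x)}$ on $[0,1]$ and $u:=0$ elsewhere, and set
\[
u_0:=N^{-1/3}L^{1/2},\qquad q(x):=\max(u(x),u_0).
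\]
When $u(\gamma_k)\ge u_0$, put
\[
d_k:=\frac1{N\rho(\gamma_k)},\qquad\tau_k:=\frac1L\log\frac1{u(\gamma_k)}\in[0,\tfrac13].
\]
Then $\log\hat k=(1-3\tau_k)L+O(1)$. For these $k$, on $\cR_1\cap\cR_1'$,
\begin{equation}\label{e:crude}
|\lambda_k-\gamma_k|+|\lambda_k'-\gamma_k|\le C_0Ld_k ,
\end{equation}
where $C_0$ does not depend on $\eps$.

Choose a smooth function $p\ge0$ on $[0,\frac13]$ such that
\begin{itemize}
\item $p(\tau)\ge2C_0/\kappa$ for $\tau\le\eps$ and for $\tau\ge\frac13-\eps$;
\item $p(\tau)\ge1-3\tau+2\eps$ for $\tau\ge\frac{1-a}3-\eps$;
\item $\int_0^{1/3}p^2\le a^3/9+C_1\eps$, with $C_1$ independent of $\eps$.
\end{itemize}
Let $\omega:=1/r$ on $[0,1]$. Extend $\omega$ to $\bbR$ by letting it decrease linearly to zero within unit distance on each side. Define
\[
f(v):=L\,p\Big(\frac{\log(1/v)}L\Big)+L^{4/3}\frac{u_0}v,\qquad
\psi(x):=\frac{\omega(x)f(q(x))}{Nq(x)}.
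\]
The second term of $f$ is needed only for the outermost particles.

\begin{lemma}\label{l:entropy}
The Lipschitz constant of $\psi$ is $O(L^{-1/6})$. For fixed $c\in\bbR$, the law of $(\lambda_k+c\psi(\lambda_k))_k$ has entropy relative to~\eqref{e:law} at most
\[
\Big(\frac4{\pi^2}\frac{c^2}{\kappa_\beta^2}\int_0^{1/3}p^2+o(1)\Big)L^3 .
\]
\end{lemma}

\begin{lemma}\label{l:onepoint}
Uniformly over $k$ with $\eps\le\tau_k\le\frac13-\eps$ and over $0\le m\lesssim L$,
\[
\bbP\big(|\lambda_k-\gamma_k|\ge\kappa_\beta md_k\big)\le N^{o(1)}\big(e^{-m^2/\log\hat k}+N^{-10}\big).
\]
\end{lemma}

We prove these two lemmas after deducing the proposition.

\begin{proof}[Proof of Proposition~\ref{p:lower}]
Let $c:=\kappa_\beta^2/\kappa$ and $c':=\kappa_{\beta'}^2/\kappa$, so that $c+c'=\kappa$. Let $\bbQ$ be the joint law of
\[
(\lambda_k+c\psi(\lambda_k))_k\quad\text{and}\quad(\lambda_k'-c'\psi(\lambda_k'))_k .
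\]
Both maps are increasing, so they preserve the labels. The entropies add, and by Lemma~\ref{l:entropy} their sum is at most $(4\pi^{-2}\int p^2+o(1))L^3$, as required.

The Lipschitz constant of $\psi$ tends to zero. So it suffices to show that, with $\bbP$-probability tending to one, all $k$ with $\hat k\le N^a$ satisfy
\begin{equation}\label{e:goal}
\lambda_k'-\lambda_k+o(1)\big(|\lambda_k-\gamma_k|+|\lambda_k'-\gamma_k|\big)\le\kappa\psi(\gamma_k).
\end{equation}
We work on $\cR_1\cap\cR_1'$. By Lemma~\ref{l:cited}(d), we may also assume that all particles lie within $L^{1/2}N^{-2/3}$ of $[0,1]$. There are three ranges of $k$.

\emph{(i) $u(\gamma_k)<u_0$.} Both deviations are $O(L^{3/4}N^{-2/3})$. For $a_N\le k\le N-a_N$ this is~\eqref{e:logrig}. For the remaining $k$ it follows from monotonicity in $k$, since $a_N^{2/3}\le L^{3/4}$. On the other hand $\psi(\gamma_k)\gtrsim L^{5/6}N^{-2/3}$, so~\eqref{e:goal} holds.

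In the other two ranges $u(\gamma_k)\ge u_0$, and so $\psi(\gamma_k)\ge Lp(\tau_k)d_k$.

\emph{(ii) $\tau_k\notin[\eps,\frac13-\eps]$.} Here~\eqref{e:goal} follows from~\eqref{e:crude} and the first property of $p$.

\emph{(iii) $\tau_k\in[\eps,\frac13-\eps]$.} Let $m:=\log\hat k+\eps L$. By the second property of $p$, it suffices to exclude $\lambda_k'-\lambda_k\ge\kappa md_k$.

Let $m_1$ and $m_2$ be the integer parts of $|\lambda_k-\gamma_k|/(\kappa_\beta d_k)$ and $|\lambda_k'-\gamma_k|/(\kappa_{\beta'}d_k)$, with $m_2=0$ if $\beta'=\infty$. On the event to be excluded, Cauchy--Schwarz gives $m_1^2+m_2^2\ge(m-2)^2$. By~\eqref{e:crude} there are $O(L^2)$ possible pairs $(m_1,m_2)$. Independence and Lemma~\ref{l:onepoint} bound the probability by
\[
N^{o(1)}\big(e^{-m^2/\log\hat k}+N^{-10}\big)\le N^{o(1)}\big(\hat k^{-1}N^{-2\eps}+N^{-10}\big).
\]
The sum of these bounds over $k$ tends to zero.
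\end{proof}

\subsection{Proof of Lemma~\ref{l:entropy}}

We first estimate the difference quotients $\psi[x,x']:=(\psi(x)-\psi(x'))/(x-x')$. Set
\[
\tilde f(v):=f(v)+\|p'\|_\infty+L^{4/3}\frac{u_0}v,\qquad
\Lambda(v,v'):=\frac{\tilde f(\min(v,v'))}{vv'(v+v')} .
\]
On $[u_0,\frac12]$ we have $\tilde f\lesssim L^{4/3}$ and $v\tilde f'(v)\le\tilde f(v)$. In particular $\Lambda$ decreases in each variable. For $v<v'$,
\[
\Big|\frac{f(v)}v-\frac{f(v')}{v'}\Big|\le\frac{(v'-v)f(v)+v|f(v)-f(v')|}{vv'}\le(v'^2-v^2)\Lambda(v,v').
\]

Suppose that $x,x'$ lie on the same side of $\frac12$, let $e\in\{0,1\}$ be the edge on that side, and assume $q(x)\le q(x')$. The functions $q^2$ and $\omega$ are Lipschitz, the former with constant $1$, and $\omega(x)\le r(e)^{-1}+Cq(x)^2$. Hence
\begin{equation}\label{e:quot}
N|\psi[x,x']|\le\frac{\Lambda(q(x),q(x'))}{r(e)}+\frac{CL^{4/3}}{q(x)}.
\end{equation}
For points on opposite sides the last term alone is an upper bound. Indeed, either $|x-x'|\ge\frac14$, or both points lie in $[\frac14,\frac34]$. It follows that the Lipschitz constant of $\psi$ is $O(L^{4/3}/(Nu_0^3))=O(L^{-1/6})$.

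Next we sum over the particles. Write $q_k:=q(\lambda_k)$. On $\cR_1$ we have $\sup|H|=o(Nu_0^3)$ by~\eqref{e:events}. So for $v\in[u_0,\frac12]$, the number of particles on the side of $e$ with $q_k\le v$ is at most
\[
(1+o(1))N\int_0^v2r(e)t^2(1+Ct^2)\,dt .
\]
For any non-negative decreasing function $h$, the sum over these particles therefore satisfies
\begin{equation}\label{e:count}
\sum_kh(q_k)\le(1+o(1))N\int_0^{1/2}h(\max(t,u_0))\,2r(e)t^2(1+Ct^2)\,dt .
\end{equation}
In particular,
\begin{equation}\label{e:small}
\frac{L^{8/3}}N\sum_kq_k^{-2}+N\sum_k\psi(\lambda_k)^2+\sum_k\psi'(\lambda_k)^2\lesssim L^{8/3}.
\end{equation}
Now apply~\eqref{e:count} to each variable of $\Lambda^2$. The terms $Ct^2$ and the region $\min(t,t')<u_0$ contribute $O(L^{8/3})$. For pairs on the side of $e$ we get
\begin{align*}
\frac1{N^2r(e)^2}\sum_{k,l}\Lambda(q_k,q_l)^2
&\le(8+o(1))\int_{u_0}^{1/2}\tilde f(t)^2\int_t^\infty\frac{dt'}{(t+t')^2}\,dt+O(L^{8/3})\\
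&\le\Big(4\int_0^{1/3}p^2+o(1)\Big)L^3 .
\end{align*}
Add the two edges and use~\eqref{e:quot}, \eqref{e:small} and Minkowski's inequality. On $\cR_1$,
\begin{equation}\label{e:energy}
\sum_{k<l}\psi[\lambda_k,\lambda_l]^2\le\Big(4\int_0^{1/3}p^2+o(1)\Big)L^3 .
\end{equation}

Finally, let $\pi_N$ be the density~\eqref{e:law} and put
\[
\Theta(s):=-\log\frac{\pi_N\big((\lambda_k+s\psi(\lambda_k))_k\big)\prod_k(1+s\psi'(\lambda_k))}{\pi_N(\lambda)} .
\]
The entropy in the lemma is $\bbE\Theta(c)$. We have $\Theta(0)=0$, and differentiating $\bbE e^{-\Theta(s)}=1$ gives $\bbE\Theta'(0)=0$. For $|s|\le|c|$,
\[
\Theta''(s)\le(1+o(1))\Big(\beta\sum_{k<l}\psi[\lambda_k,\lambda_l]^2+\sum_k\psi'(\lambda_k)^2\Big)+CN\sum_k\psi(\lambda_k)^2 .
\]
The right side is always $O(N^2)$, so $\cR_1^\complement$ contributes $o(1)$ to its mean. Taylor's formula, \eqref{e:small} and~\eqref{e:energy} give
\[
\bbE\Theta(c)\le\Big(2\beta c^2\int_0^{1/3}p^2+o(1)\Big)L^3 .
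\]
This is the claim, since $2\beta=4/(\pi^2\kappa_\beta^2)$.\qed

\subsection{Proof of Lemma~\ref{l:onepoint}}

Suppose that $\lambda_k\ge x_*:=\gamma_k+\kappa_\beta md_k$. Then $H(x)>NF(x)-k$ for $x<x_*$, and $NF(x_*)=k+\kappa_\beta m+o(1)$. Hence
\[
H\ge\kappa_\beta m-2L^{1/2}\quad\text{on }I:=(x_*-L^{1/2}d_k,\,x_*).
\]
Choose $w$ so that $\re z$ is the midpoint of $g^{-1}(I)$ and $\im z=L^{-1/4}|g^{-1}(I)|$. This point is admissible, with $\ell(w)\asymp L^{1/4}$ and $\theta/y\asymp\hat kL^{-1/4}$. By Lemma~\ref{l:cov}, $\var Y(w)\le\frac12\log\hat k$.

The mass of $P_w$ outside $g^{-1}(I)$ is $O(L^{-1/4})$. So on $\cR_1$, by~\eqref{e:events},
\[
X_\beta(w)\ge m':=m-CL^{17/20}.
\]
Apply Lemma~\ref{l:comp}(b) to $\Psi(v):=\sigma(b(v-m'))$, where $b:=2m/\log\hat k\lesssim1$. We have $\Psi\ge\frac12$ on $[m',\infty)$, and
\[
\bbE\Psi(Y(w))\le\exp\big(\tfrac14b^2\log\hat k-bm'\big)=N^{o(1)}e^{-m^2/\log\hat k}.
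\]
This bounds the upper deviation. The lower deviation is treated in the same way, using $-X_\beta$ and an interval to the right of $\gamma_k-\kappa_\beta md_k$.\qed

\section{Proofs of auxiliary lemmas}\label{s:aux}

\begin{proof}[Proof of Lemma~\ref{l:change}]
We follow~\cite{Shc}. At the left edges, $F^{2/3}$ and $F_{\rm sc}^{2/3}$ extend analytically with non-zero derivative. The same holds for $(1-F)^{2/3}$ and $(1-F_{\rm sc})^{2/3}$ at the right edges. So $g$ is analytic and injective in a complex neighborhood of $[-2,2]$, and the kernel
\begin{equation}\label{e:kernel}
T(x,x'):=\frac{g'(x)}{g(x)-g(x')}-\frac1{x-x'}
\end{equation}
is analytic there. Take $I_0$ compactly contained in this neighborhood. Changing variables in~\eqref{e:law} gives
\[
\partial_kU=\beta\sum_lT(x_k,x_l)-\frac{\beta N}2\big(V'(g(x_k))g'(x_k)-x_k\big)+O(1).
\]
The equilibrium equations for $\rho$ and $\rho_{\rm sc}$ give
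\[
\int T(x,x')\rho_{\rm sc}(x')dx'=\tfrac12\big(V'(g(x))g'(x)-x\big)
\]
on $(-2,2)$, and hence on $I_0$ by analyticity. After integrating by parts,
\[
\partial_kU=\beta\int H(g(x'))\,\partial_{x'}T(x_k,x')\,dx'+O(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:comp}]
\emph{Step 1: the generator.} Regard the points $x_k$ of Lemma~\ref{l:change} as unordered, and put
\[
\cL:=\frac2{\beta N}\sum_k\Big(\partial_k^2+\Big(\sum_{l\ne k}\frac\beta{x_k-x_l}-\frac{\beta N}2x_k+\partial_kU\Big)\partial_k\Big).
\]
Let $\chi:=\prod_k\chi_0(x_k)$, where $\chi_0:\bbR\to[0,1]$ is smooth, supported in $I_0$ and equal to $1$ near $[-2,2]$. For smooth symmetric $G$, integration by parts gives
\begin{equation}\label{e:ibp}
\bbE[\chi\,\cL G]=-\frac2{\beta N}\bbE[\nabla\chi\cdot\nabla G].
\end{equation}
This holds for every $\beta>0$, because $|x|^\beta$ is locally absolutely continuous. On $\cR$ we have $\chi=1$ and $\nabla\chi=0$.

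Define $s(z):=N^{-1}\sum_k(x_k-z)^{-1}$, $\Delta(z):=s(z)-w$ and
\[
\Phi(w):=\sum_k\log(x_k-z)-N\int\log(x-z)\rho_{\rm sc}(x)dx+\big(\tfrac12-\tfrac1\beta\big)\log(1-w^2).
\]
Then $X_\beta=\sqrt{\beta/2}\,\im\Phi$. Symmetrizing the double sum in $\cL\Phi$ gives
\[
\cL\Phi=-N(s^2+zs+1)+\big(1-\tfrac2\beta\big)s'+\frac2{\beta N}\sum_k\frac{\partial_kU}{x_k-z}.
\]
We have $s^2+zs+1=\Delta^2+(w-1/w)\Delta$ and $dw/dz=w^2/(1-w^2)$. Also
\[
w\Phi'(w)=N(w-1/w)\Delta-\big(1-\tfrac2\beta\big)\frac{w^2}{1-w^2}.
\]
Therefore
\begin{equation}\label{e:drift}
\cL\Phi=-w\Phi'(w)+\Xi,\qquad
\Xi:=-N\Delta^2+\big(1-\tfrac2\beta\big)\Delta'+\frac2{\beta N}\sum_k\frac{\partial_kU}{x_k-z}.
\end{equation}

The second order coefficients in $\cL[\Psi(X_\beta)]$ are
\[
\Gamma(w,w'):=\frac1N\sum_kP_w(x_k)P_{w'}(x_k).
\]
In the expansion of $(x-z)^{-1}=w/(1+xw+w^2)$ in powers of $w$, the coefficients are Chebyshev polynomials, orthonormal for $\rho_{\rm sc}$. So the deterministic counterpart of $\Gamma$ is
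\begin{equation}\label{e:gamma0}
\Gamma_0(w,w'):=\int P_wP_{w'}\rho_{\rm sc}=\sum_{n\ge1}\im w^n\,\im w'^n .
\end{equation}

\emph{Step 2: interpolation.} Take the $\xi_n$ independent of $\lambda$. For $t\ge0$ set
\[
Y_t(w):=\sum_{n\ge1}\xi_n\sqrt{\frac{1-e^{-2nt}}n}\,\im w^n,\qquad
I(t):=\bbE\Big[\chi\,\Psi\Big(\big(X_\beta(e^{-t}w_i)+Y_t(w_i)\big)_i\Big)\Big].
\]
Then $\bbE\Psi(X_\beta)\le I(0)+\bbP(\cR^\complement)$ and $I(\infty)\le\bbE\Psi(Y)$. By~\eqref{e:gamma0},
\[
\partial_t\cov(Y_t(w),Y_t(w'))=2\Gamma_0(e^{-t}w,e^{-t}w').
\]
Gaussian integration by parts and~\eqref{e:drift} now yield
\begin{equation}\label{e:Iprime}
I'(t)=\bbE[\chi\,\cL\Psi]-\bbE\Big[\chi\Big(\sqrt{\beta/2}\sum_i\partial_i\Psi\,\im\Xi_i+\sum_{i,l}\partial_i\partial_l\Psi\,(\Gamma-\Gamma_0)_{il}\Big)\Big].
\end{equation}
Here $\Xi$, $\Gamma$ and $\Gamma_0$ are evaluated at the points $e^{-t}w_i$, and $\cL$ acts on the particles.

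\emph{Step 3: part (a).} Let $z_i:=z(e^{-t}w_i)$ and $\delta_i:=(y_i+t)(\theta_i+t)$. Since $\im z_i\gtrsim e^t/N$, the contribution of $\cR^\complement$ to~\eqref{e:Iprime} is at most $N^Ce^{-t}\bbP(\cR^\complement)$. By~\eqref{e:ibp}, this accounts for the whole of the first term.

On $\cR$, the function $H\circ g$ is supported in an interval at distance $\gtrsim\delta_i$ from $z_i$. For $[-2,2]$ this follows from the identity
\[
|z(e^{-y+i\theta})+2\cos\phi|=4\,\big|\sin\tfrac{\theta+\phi+iy}2\big|\,\big|\sin\tfrac{\theta-\phi+iy}2\big|
\]
and its mirror image. For the part outside $[-2,2]$ it follows from $|z_i\pm2|\gtrsim(\theta_i+t)^2\gtrsim N^{-2/3+2\eps}$. Next,
\[
\Delta(z)=-\frac1N\int\frac{H(g(x))}{(x-z)^2}dx,\qquad
\Gamma-\Gamma_0=\frac1N\int H(g(x))(P_wP_{w'})'(x)\,dx .
\]
So on $\cR$,
\[
|\Delta(z_i)|\lesssim\frac{N^{\eps/4}}{N\delta_i},\qquad
|\Delta'(z_i)|\lesssim\frac{N^{\eps/4}}{N\delta_i^2},\qquad
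|(\Gamma-\Gamma_0)_{il}|\lesssim\frac{N^{\eps/4}}N\big(\delta_i^{-2}+\delta_l^{-2}\big).
\]
The last term of $\Xi_i$ has imaginary part $O(N^{\eps/4}\im s(z_i))$, and $\im s(z_i)\le\theta_ie^{-t}+|\Delta(z_i)|$. With $\delta:=\min_i\delta_i$, the hypotheses on $\Psi$ give
\begin{equation}\label{e:gron}
|I'(t)|\le E(t)I(t)+N^Ce^{-t}\bbP(\cR^\complement),
\end{equation}
where
\[
E(t):=C\alpha^2N^{\eps/2}\Big(\frac1{N\delta^2}+\frac1{N\delta}+N^{-\eps}e^{-t}\Big).
\]

Let $\ell:=\min_i\ell(w_i)$. We have $\delta_i\ge y_i\theta_i$, $\delta_i^2\ge ty_i\theta_i^2$ and $\delta_i\ge t^2$. Hence
\[
\frac1{N\delta^2}\lesssim\min\Big(N,\frac1{\ell t},\frac1{Nt^4}\Big),\qquad
\frac1{N\delta}\lesssim\min\Big(N^{-\eps},\frac1{Nt^2}\Big),
\]
and so
\[
\int_0^\infty E(t)\,dt\lesssim\alpha^2N^{\eps/2}\big(L/\ell+N^{-\eps}\big)=o(1).
\]
Gronwall's inequality, run backwards from $t=\infty$ in~\eqref{e:gron}, proves (a).

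\emph{Step 4: part (b).} Let $t_1\ge0$ be the first time at which $\ell(e^{-t}w_1)\ge N^\eps$. Step 3 applies for $t\ge t_1$. Its bound for the term containing $U$ applies for all $t$. It remains to improve the other terms for $t<t_1$.

For such $t$ we have $\eta:=\im z_1\asymp(y_1+t)\theta_1\lesssim N^{-2\eps}\theta_1^2$. Take $z$ with $|z-z_1|\le\eta/2$. Then $\im g(z)\asymp\eta$, and $\re g(z)$ lies in $[0,1]$ at distance $\asymp\theta_1^2$ from the nearer edge. Since the kernel~\eqref{e:kernel} is analytic, on $\cR$,
\[
\Delta(z)=g'(z)\,(s_N-m_V)(g(z))+O(N^{\eps/4-1}).
\]
Apply Lemma~\ref{l:cited}(b) with $n=\lceil L\rceil$, and use Cauchy's formula for $\Delta'$. This gives
\[
\Big\|\mathbf 1_\cR\big(N\eta|\Delta(z_1)|+N\eta^2|\Delta'(z_1)|\big)\Big\|_n\lesssim\sqrt L .
\]
By Markov's inequality, for any fixed $A$ this random variable is at most $C_A\sqrt L$ outside an event of probability $N^{-A}$.

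When $J=1$ we have $\Gamma-\Gamma_0=\frac12(\eta^{-1}\im\Delta-\re\Delta')$. So for $t<t_1$, inequality~\eqref{e:gron} holds with $N^{\eps/2}/(N\delta^2)$ replaced by $CL/(N\eta^2)$, and with $\bbP(\cR^\complement)$ replaced by $2N^{-A}$. Finally,
\[
\int_0^{t_1}\frac{L}{N\eta^2}\,dt\lesssim\frac L{\ell(w_1)}\lesssim L^{3/4}.
\]
Gronwall's inequality, with $A$ large, proves (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:cov}]
Summing the series gives
\[
\cov(Y(w),Y(w'))=\frac12\log\frac{|1-ww'|}{|1-w\overline{w'}|}.
\]
For small $\zeta$ we have $|1-e^{-\zeta}|=e^{-\re\zeta/2}|\zeta|(1+O(|\zeta|^2))$ and $|1+e^{-\zeta}|=2e^{-\re\zeta/2}(1+O(|\zeta|^2))$. Apply these with $\zeta=y+y'-i(\theta\pm\theta')$, the first at equal edges and the second at opposite edges.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:min}]
We use the standard comparison with a branching random walk. We may assume $C\ge0$. Let $b:=\lceil\log M\rceil$ and $n:=\lfloor\log M/\log b\rfloor-1$. Consider only the indices $u=\sum_{i=1}^n2u_ib^i$ with integer digits $0\le u_i<b/4$. If the highest digit at which $u$ and $v$ differ is the $i$th, then $|u-v|\ge b^i$.

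Let $W_u^*:=\sum_{i=1}^n\xi_{u_n,\dots,u_i}$, where the summands are independent centered Gaussians of variance $(\log b-C)/2$. For $u,v$ as above,
\[
\bbE(W_u^*-W_v^*)^2=i(\log b-C)\le\bbE(W_u-W_v)^2 .
\]
Choosing the digits greedily from the top shows that $\bbE\max_uW_u^*\ge(1-o(1))n\log b$. The Sudakov--Fernique inequality and the symmetry of $W$ finish the proof.
\end{proof}

\end{document}
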